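\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem,geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\fh}{\mathfrak h}
\newcommand{\se}{\mathsf e}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spn}{span}

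\begin{document}

\title[Mixing for random nonlinear wave equations]{Exponential mixing for random nonlinear wave equations:\\ one noise profile in an arbitrary ball}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{37A25, 37H15, 35L71, 93C20}
\keywords{Exponential mixing; Nonlinear wave equations; Degenerate noise; Lyapunov exponents; Gaussian beams}

\begin{abstract}
We prove a criterion for exponential mixing of analytic random dynamical systems without smoothing. It does not ask for controllability of the linearized system. It asks instead that the states reached by small controls do not lie on an analytic hypersurface.

We apply it to the cubic wave equation with localized damping in a bounded domain of $\R^3$. Exponential mixing holds for bounded noise of any size, supported in an arbitrary open set and renewed with an arbitrary period. The noise may consist of one generic spatial profile, multiplied by a scalar process with finitely many modes per period. This removes the geometric condition on the noise, and the lower bound on its period, from a theorem of Liu, Wei, Xiang, Zhang and Zhao.
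\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

How little randomness is needed to give a nonlinear evolution equation a unique, attracting statistical equilibrium? For waves with localized forcing, the reference result is due to Liu, Wei, Xiang, Zhang and Zhao \cite{LWXZZ}. They prove exponential mixing for
\[
\Box u+a(x)\partial_tu+u^3=\eta
\]
when the damping $a$ and the bounded noise $\eta$ both act near a large portion of the boundary. Their noise is renewed at long time intervals, and the number of its spatial modes depends on its size. A geometric condition on $a$ is natural, since high frequencies must be dissipated. There is no such reason for a condition on $\eta$.

\begin{center}
\emph{Can a scalar noise, acting in an arbitrarily small ball, make a nonlinear wave mix?}
\end{center}

\noindent We show that it can; see Theorem~\ref{thm:B} and Corollary~\ref{cor:C}. The proof goes through an abstract criterion, Theorem~\ref{thm:A}, and draws on three subjects.
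\begin{enumerate}[leftmargin=3em]
\item \emph{Coupling} reduces mixing to stabilization of the linearized system on average.
\item \emph{Smooth ergodic theory} turns a failure of stabilization into an analytic function of the state that the control cannot change.
\item \emph{Nonlinear geometric optics} shows that the wave equation has no such function.
\end{enumerate}

\subsection{Probabilistic framework}

\subsubsection{Historical background}
Mixing under noise with few Fourier modes was established by Hairer and Mattingly \cite{HM} for white noise, and by Kuksin, Nersesyan and Shirikyan \cite{KNS} for bounded noise. Shirikyan \cite{Shi15,Shi21} used control theory to treat noise that is localized in space. Recent results on localized noise for parabolic equations include \cite{LXZ1,LXZ2,NS26}.

The criterion of \cite{LWXZZ} replaces parabolic smoothing by asymptotic compactness. It has since been applied and extended to the Schr\"odinger and KdV equations \cite{CXZZ1,CXZ,CXZZ2}. For the cubic wave equation on the torus with strictly positive damping, Liu and Lu \cite{LL} obtain a spectral gap under Brownian forcing with as few as four profiles. Their saturation condition does not allow all the profiles to vanish on an open set.

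\subsubsection{An obstruction, and an idea from smooth ergodic theory}
In these works the decisive step is a controllability property of the linearized equation. For waves and a localized noise, it amounts to unique continuation for $\Box-a\partial_t+3u^2$, with a potential that is not known to be analytic in time. Tataru's theorem \cite{Tataru} is then unavailable. For general time-dependent potentials unique continuation is false \cite{AB}, and it can fail even from a region satisfying the geometric control condition \cite{FLL,LLZ}.

We do not prove unique continuation. We need only exclude those invisible adjoint solutions that belong to a nonnegative Lyapunov exponent. They form a finite-dimensional space. If this space is nontrivial for \emph{almost every} noise, we show that the degeneracy integrates to a nonlinear one, which the nonlinear terms of the equation can contradict.

\subsubsection{A general framework}
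Consider $x_{n+1}=S(x_n,\zeta_n)$ in a Hilbert space, with bounded i.i.d.\ noise $\zeta_n$. Suppose that $S$ is analytic and weakly continuous, and that $D_xS$ is an invertible, compact perturbation of a fixed stable operator. In rough terms, the remaining hypotheses are the following.
\begin{enumerate}[leftmargin=3em]
\item[(a)] (Asymptotic compactness) A compact invariant set attracts all paths exponentially.
\item[(b)] (Irreducibility) Some point can be approached from everywhere in that set.
\item[(c)] (Nonlinear controllability) Along a trajectory in that set, small controls are not confined to a weakly closed analytic hypersurface for arbitrarily long times.
\end{enumerate}

\begin{thm}\label{thm:A}
Under these hypotheses, the process has a unique invariant measure and mixes exponentially, provided that the noise contains sufficiently many control directions.
\end{thm}

The precise statement is Theorem~\ref{thm:criterion}. Hypotheses (a) and (b) are taken from \cite{LWXZZ}, while (c) replaces the coupling condition of that paper.

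\subsection{Random wave equations}

Let $D\subset\R^3$ be a bounded, connected, open set with smooth boundary and outer normal $n(x)$. Write $\Box_a=\partial_t^2-\Delta+a(x)\partial_t$ and $u[t]=(u,\partial_tu)(t)$. We study
\begin{equation}\label{eq:NLW}
\Box_au+u^3=\eta(t,x),\qquad u|_{\partial D}=0,\qquad u[0]=u^0.
\end{equation}
The Dirichlet condition is understood in all the equations below. Let $e_j,\lambda_j$ be the Dirichlet eigenfunctions and eigenvalues of $-\Delta$, let $H^s$ be the domain of $(-\Delta)^{s/2}$, and put $\cH^s=H^{1+s}\times H^s$. The phase space is $\cH=\cH^0$, and the energy is
\[
E(u_0,u_1)=\int_D\tfrac12|\nabla u_0|^2+\tfrac12u_1^2+\tfrac14u_0^4 .
\]

\subsubsection{Main result}
A \emph{$\Gamma$-type domain} is the intersection of $D$ with a $\delta$-neighbourhood of $\{x\in\partial D:(x-x_0)\cdot n(x)>0\}$, where $\delta>0$ and $x_0\notin\overline D$. Our assumption on the damping is that of \cite{LWXZZ}.
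\begin{enumerate}[leftmargin=3em]
\item[\bf(S1)] $a\in C^\infty(\overline D)$ is nonnegative, and has a positive lower bound on a $\Gamma$-type domain.
\item[\bf(S2)] The $\rho_{jk}$ are probability densities of bounded variation, whose supports lie in $[-1,1]$ and contain $0$.
\end{enumerate}
Let $(\alpha_k)_{k\ge1}$ be a smooth orthonormal basis of $L^2(0,1)$, and $\alpha_k^T(t)=T^{-1/2}\alpha_k(t/T)$. A \emph{profile} is a nonzero real function in $C^\infty(\overline D)$ that vanishes on $\partial D$. Given finitely or countably many profiles $g_j$ and numbers $b_{jk}\ge0$, the noise is
\begin{equation}\label{eq:noise}
\eta(nT+t,x)=\sum_{j,k}b_{jk}\theta_{jk}^n\alpha_k^T(t)g_j(x),\qquad 0\le t<T,\quad n\ge0 .
\end{equation}
Here the $\theta_{jk}^n$ are independent, with densities $\rho_{jk}$. We assume that
\begin{equation}\label{eq:size}
\sum_{j,k}b_{jk}\|g_j\|_{H^{4/7}}\|\alpha_k\|_{L^\infty(0,1)}\le B_0T^{1/2}.
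\end{equation}

\begin{definition}\label{def:sep}
For a finite set $G$ of profiles, let $\mathscr A(G)$ be the smallest real algebra of functions that contains the products $gg'$ and is stable under the operations $(f,f')\mapsto gg'\,\nabla f\cdot\nabla f'$, where $g,g'\in G$. We call $G$ \emph{separating} if there is a nonempty open set $O\subset D$ such that, for all $x\in O$ and $y\in\overline D\setminus\{x\}$, some $f\in\mathscr A(G)$ satisfies $f(x)\ne f(y)$.
\end{definition}

No condition is placed on the size or position of $O$. We say that \eqref{eq:NLW} is \emph{exponentially mixing} if the Markov process $u^n=u[nT]$ has a unique invariant measure $\mu_*$ on $\cH$, this measure has compact support, and for some $C,\beta>0$,
\begin{equation}\label{eq:mixing}
\|\mathscr D(u^n)-\mu_*\|_L^*\le Ce^{-\beta n}\big(1+\E\,E(u^0)\big),\qquad n\ge0,
\end{equation}
for every $u^0$ independent of the noise. Here $\mathscr D$ denotes the law and $\|\cdot\|_L^*$ the dual-Lipschitz distance.

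\begin{thm}\label{thm:B}
Assume {\bf(S1)} and {\bf(S2)}, and let $\{g_1,\dots,g_J\}$ be separating. For every $T>0$, $B_0>0$ and every sequence of positive numbers $c_k$, there is an integer $N$ with the following property. If \eqref{eq:size} holds and
\[
b_{jk}\ge c_k\qquad\text{for }j\le J,\ k\le N,
\]
then \eqref{eq:NLW} is exponentially mixing. In particular, it is exponentially mixing whenever \eqref{eq:size} holds and $b_{jk}>0$ for $j\le J$ and all $k$.
\end{thm}

\begin{cor}\label{cor:C}
Assume {\bf(S1)} and {\bf(S2)}, and let $T>0$ be arbitrary.
\begin{enumerate}[leftmargin=2em]
\item[\rm(1)] Let $K\subset D$ be any closed ball. For $g$ in an open dense subset of the smooth functions supported in $K$, Theorem~\ref{thm:B} applies with $J=1$ and $g_1=g$. The noise can then be taken of the form $\xi(t)g(x)$, with $\xi$ scalar.
\item[\rm(2)] Let $\chi\in C^\infty(\overline D)$ be any nonzero function, and $g_j=\chi e_j$. Then Theorem~\ref{thm:B} applies, with $J$ depending only on $D$ and $\chi$.
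\item[\rm(3)] If moreover $\chi$ has a positive lower bound on a $\Gamma$-type domain, then for every $B_0$ there is $N$ such that \eqref{eq:NLW} is exponentially mixing whenever \eqref{eq:size} holds and $b_{jk}>0$ for $j,k\le N$.
\end{enumerate}
\end{cor}

\subsubsection{Discussion of the result}
Since $\|\chi e_j\|_{H^{4/7}}\le C\lambda_j^{2/7}$, the main theorem of \cite{LWXZZ}, their Theorem B, is contained in part (3). It is the case where $T$ exceeds a threshold depending on $D,a,\chi$. Parts (1) and (2) go further in two directions.
\begin{enumerate}[leftmargin=2em]
\item The support of the noise is arbitrary. It need not satisfy the geometric control condition, meet the damping region, or have every point of $D$ in sight.
\item The number of spatial profiles does not depend on the size $B_0$ of the noise, and generically one is enough. No roughness in time is needed.
\end{enumerate}

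Three points are left open. First, in Theorem~\ref{thm:B} the number $N$ of time modes depends on the lower bounds $c_k$. We remove this dependence only in case (3). Second, we keep {\bf(S1)}. It is used only through Proposition~\ref{prop:known}, whose uniform estimates we cannot prove under the geometric control condition alone. Third, our control argument needs some hypothesis on the profiles: if $D$ is a ball and $a,g_j$ are radial, the control never leaves the radial functions. We do not know whether mixing can fail in that case.

\subsection{Overview of the proof}

\subsubsection{Coupling}
We correct the noise by a regularized least-squares feedback, as in \cite{KNS}, and pay for the correction in total variation, as in \cite{Shi15}. It suffices that the linearized closed loop contracts in logarithmic mean. A related multiplier with negative mean logarithm appears in \cite{LLS}. The last step is the weak Harris argument of \cite{HMS}.

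\subsubsection{From linear to nonlinear degeneracy}
If no feedback contracts in mean, there is an invisible unstable subspace. Under a suitable feedback, almost every perturbation produced by the noise then decays to first order. A two-constants argument over dyadic scales upgrades this to all orders. Hence the states reached by small controls lie on a stable manifold of positive codimension.

\subsubsection{Nonlinear controllability}
Suppose that an analytic function of the final state is constant on a space of controls. We enlarge this space by taking limits of second derivatives in rapidly oscillating directions. This is a local form of the saturation method of Agrachev and Sarychev \cite{AS}; see \cite{DN} for the use of squared gradients and \cite{BDP} for that of the Stone--Weierstrass theorem. Saturation alone cannot leave the support of the profiles. To leave it, we send Gaussian beams along billiard rays that return to that support. Such a beam acts on the solution as a potential carried by the ray. Two of these potentials, travelling in opposite directions, interact with a logarithmic divergence at the point where they meet, and this produces a new control there. The use of higher derivatives to probe a region through interacting waves comes from inverse problems \cite{KLU}.

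\subsection{Organization of the paper}
Section~\ref{sec:criterion} proves the criterion, and Section~\ref{sec:waves} collects estimates for the wave equation. Section~\ref{sec:control} contains the control argument. Section~\ref{sec:end} proves Theorem~\ref{thm:B} and Corollary~\ref{cor:C}. The appendix recalls the facts on billiards and Gaussian beams that we use.

\section{Mixing criterion for analytic random dynamical systems}\label{sec:criterion}

\subsection{Settings and general results}

Let $\cX,\cZ$ be real separable Hilbert spaces, with norms $|\cdot|$. The inner product $(\cdot,\cdot)$ of $\cX$ is extended bilinearly to its complexification. Let $\cE\subset\cZ$ be weakly compact. We give it the weak topology, which is metrizable. Consider
\[
x_{n+1}=S(x_n,\zeta_n),
\]
where $S\colon\cX\times\cZ\to\cX$ and the $\zeta_n$ are i.i.d.\ with law $\ell$ on $\cE$. We write $S_n$ for the iterates and $P_n$ for the transition functions.

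Fix nonzero vectors $\se_1,\se_2,\ldots\in\cZ$, with closed span $\mathcal U$, and densities $\rho_i$ of bounded variation supported in $[-1,1]$. We say that $\ell$ \emph{contains $N$ modes} with amplitudes $b_1,\dots,b_N>0$ if it is the law of $\sum_{i\le N}b_i\theta_i\se_i+\zeta'$, where $\theta_1,\dots,\theta_N,\zeta'$ are independent and $\theta_i$ has density $\rho_i$.

\begin{enumerate}[leftmargin=3em]
\item[\bf(AC)] There are a compact set $\cY$ with $S(\cY\times\cE)\subset\cY$, a measurable function $\mathcal V$ and $\kappa>0$ such that $\dist(S_n(x;\zeta),\cY)\le\mathcal V(x)e^{-\kappa n}$ for all $x\in\cX$, $n\ge0$, $\zeta\in\cE^n$.
\item[\bf(R)] The map $S$ is smooth, and it and its derivatives are bounded on bounded sets. On $\cY\times\cE$ the maps $S$, $D_xS$, $D_\zeta S\,\se_i$ are norm continuous, $D_xS$ is invertible, and $D_xS-U$ is compact for a fixed operator $U$ of spectral radius less than $1$. On complex balls of a fixed radius about the points of $\cY\times\cE$, the map $S$ has uniformly bounded, holomorphic, weakly sequentially continuous extensions.
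\item[\bf(I)] There is $x_*$ such that, for every $\eps>0$, $\inf_{x\in\cY}P_m(x,B(x_*,\eps))>0$ for some $m$.
\end{enumerate}

A \emph{trajectory} is a sequence $\omega=(x_k,\zeta_k)_{k\in\Z}$ in $\cY\times\cE$ with $x_{k+1}=S(x_k,\zeta_k)$. Let $\sigma$ be the shift on trajectories. For $\xi\in\R^{nN}$ put $\iota\xi=(\sum_{i\le N}\xi_{ki}\se_i)_{0\le k<n}\in\cZ^n$. At $(x_0;\zeta_0,\dots,\zeta_{n-1})$, set
\[
B_n(\omega)=D_xS_n,\qquad A_{n,N}(\omega)=D_\zeta S_n\circ\iota .
\]

\begin{definition}\label{def:hidden}
A vector $\varphi\in\cX$ is \emph{invisible} along $\omega$ if it is orthogonal to the range of $A_{n,N}(\sigma^{-n}\omega)$ for all $n,N$. It is \emph{hidden} along $\omega$ if, for arbitrarily large $n$, there is a bounded, holomorphic, weakly sequentially continuous function $h$ on a complex ball about $x_n$ such that $Dh(x_n)B_n(\omega)=(\varphi,\cdot)$ and
\[
h\big(S_{2n}(x_{-n};\zeta_{-n}+\xi_{-n},\dots,\zeta_{n-1}+\xi_{n-1})\big)=h(x_n)
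\]
for all sufficiently small $\xi_k\in\mathcal U$.
\end{definition}

Our controllability hypothesis, and its stronger linear counterpart, read as follows.
\begin{enumerate}[leftmargin=3em]
\item[\bf(C)] No trajectory has a nonzero hidden vector.
\item[\bf(C$'$)] No trajectory has a nonzero invisible vector.
\end{enumerate}

\begin{theorem}\label{thm:criterion}
Assume {\bf(AC)}, {\bf(R)} and {\bf(C)}, and let $c_i>0$. There is $N$ with the following property. If a law $\ell$ on $\cE$ satisfies {\bf(I)} and contains $N$ modes with amplitudes $b_i\ge c_i$, then the process has a unique invariant measure $\mu_*$, which is supported in $\cY$, and for some $C,\beta>0$,
\begin{equation}\label{eq:abstractmix}
\|P_n(x,\cdot)-\mu_*\|_L^*\le C(1+\mathcal V(x))e^{-\beta n},\qquad x\in\cX,\ n\ge0.
\end{equation}
If {\bf(C$'$)} is assumed in place of {\bf(C)}, there is $N$ for which the same holds with arbitrary amplitudes $b_i>0$.
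\end{theorem}

\subsection{Proof of exponential mixing}
We assume {\bf(AC)} and {\bf(R)} throughout. The proof has four parts.

\subsubsection{Contraction in mean implies mixing}
With $A=A_{n,N}$ and $B=B_n$, put
\[
\Phi_{n,N}=-(N^{-1}+A^*A)^{-1}A^*B,\qquad M_{n,N}=B+A\Phi_{n,N}.
\]
The vector $\xi=\Phi_{n,N}v$ minimizes $|Bv+A\xi|^2+N^{-1}|\xi|^2$. The feedback $\Phi_{n,N}$ is defined on all of $\cX\times\cZ^n$, with derivatives bounded on bounded sets. Define
\[
Q_{n,N}=\max\Big\{e^{-n},\ \sup_{|v|\le1}\min_\xi\big(|Bv+A\xi|^2+N^{-1}|\xi|^2\big)^{1/2}\Big\}.
\]
This function is continuous on $\cY\times\cE^n$ and nonincreasing in $N$. It satisfies $\|M_{n,N}\|\le Q_{n,N}$ and $|\log Q_{n,N}|\le Cn$. Also $\|M_{n,N}\|\le\|B_n\|$. For $(x,\zeta)\in\cY\times\cE^n$, the \emph{closed-loop map} is
\begin{equation}\label{eq:closed}
F(w)=S_n\big(x+w;\zeta+\iota\Phi_{n,N}(x,\zeta)w\big)-S_n(x;\zeta)=M_{n,N}w+O(|w|^2).
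\end{equation}

The next lemma is a variant of \cite[Proposition 5.6]{Shi15}.

\begin{lemma}\label{lem:TV}
Let $\ell$ contain $N$ modes, and let $\zeta$ have law $\ell^{\otimes n}$. For $x\in\cY$, the law of $\zeta+\iota\Phi_{n,N}(x,\zeta)w$ is within $C|w|$ of $\ell^{\otimes n}$ in total variation. The law of $\zeta+\iota\xi$ is within $C|\xi|$ of $\ell^{\otimes n}$.
\end{lemma}

\begin{proof}
Condition on the components $\zeta'$. It remains to consider a density $\rho$ of bounded variation on $\R^{nN}$, supported in $[-1,1]^{nN}$, and a map $\Psi=\mathrm{Id}+\psi$ with $\|\psi\|_{C^1([-2,2]^{nN})}\le\eps$. We may take $\eps$ small, so that $\Psi$ is injective on this cube. After mollification we may take $\rho$ smooth. The total variation distance between $\Psi_*\rho$ and $\rho$ is at most a constant times
\[
\int_{[-2,2]^{nN}}|\rho-(\rho\circ\Psi)\det D\Psi|\le C\eps(1+\|\nabla\rho\|_{L^1}).\qedhere
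\]
\end{proof}

\begin{proposition}\label{prop:coupling}
Suppose that $\ell$ satisfies {\bf(I)} and contains $N$ modes, and that for some $n$,
\begin{equation}\label{eq:mean}
\sup_{x\in\cY}\E_x\log Q_{n,N}<0 .
\end{equation}
Then the conclusion of Theorem~\ref{thm:criterion} holds for $\ell$.
\end{proposition}

\begin{proof}
Since $\log Q_{n,N}$ is bounded, $\sup_x\E_xQ_{n,N}^p<1$ for some $p\in(0,1)$. Let $\mathsf W$ be the Wasserstein distance on $\cY$ for the metric $d(x,x')=\min\{1,(|x-x'|/\delta)^p\}$. If $w=x'-x$ satisfies $|w|<\delta$, then \eqref{eq:closed} and Lemma~\ref{lem:TV} give
\[
\mathsf W(P_n(x,\cdot),P_n(x',\cdot))\le\E_x(Q_{n,N}+C\delta)^p\,d(x,x')+C|w|\le\alpha\,d(x,x'),
\]
with $\alpha<1$ for small $\delta$. For all other pairs $d(x,x')=1$, so $P_n$ does not increase $\mathsf W$.

Since $\cY$ is invariant, the bound in {\bf(I)} persists when $m$ is increased. Take $m$ to be a large multiple of $n$. The independent coupling then gives $\mathsf W(P_m(x,\cdot),P_m(x',\cdot))\le1-c$ for all $x,x'\in\cY$, with $c>0$. Hence $P_m$ is a strict contraction for $\mathsf W$. It follows that $P_k(x,\cdot)$ converges exponentially, uniformly in $x\in\cY$, to a measure $\mu_*$. This measure is invariant by the Feller property.

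We extend the estimate to $\cX$ as in \cite[Proposition 2.4]{LWXZZ}. Let $L\ge1$ be a Lipschitz constant of the maps $S(\cdot,\zeta)$, $\zeta\in\cE$, on the unit neighbourhood of $\cY$. If $\mathcal V(x)e^{-\kappa j}\le1$, compare the path after time $j$ with the one issued from a point of $\cY$ nearest to $x_j$. This gives
\[
\|P_{j+k}(x,\cdot)-\mu_*\|_L^*\le2L^k\mathcal V(x)e^{-\kappa j}+Ce^{-\beta_0k}.
\]
If $\mathcal V(x)e^{-\kappa j}>1$, this inequality is trivial. Taking $k$ to be a small fraction of $j+k$ yields \eqref{eq:abstractmix}, and uniqueness follows.
\end{proof}

\subsubsection{The invisible subspace}
Let $\ell$ be any law on $\cE$, and $\mu$ an ergodic invariant measure on $\cY$. Denote by $\mathbf P$ the corresponding stationary law on trajectories, and by $\mathbf E$ its expectation. The cocycle $B_n$ is continuous and invertible, and $B_n-U^n$ is compact. The multiplicative ergodic theorem for quasi-compact cocycles \cite{Ruelle,Thieullen,LianLu} therefore gives $\lambda_0\in(0,1)$ and a measurable invariant splitting $\cX=E^u(\omega)\oplus E^s(\omega)$, with $\dim E^u<\infty$, such that almost surely
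\begin{gather*}
\limsup_n\tfrac1n\log\|B_n|_{E^s}\|<-\lambda_0,\qquad \limsup_n\tfrac1n\log\|(B_n|_{E^u})^{-1}\|\le0,\\
\limsup_n\tfrac1n\log\|\pi(\sigma^n\omega)\|\le0 .
\end{gather*}
Here $\pi$ is the projection onto $E^u$ along $E^s$. Let $\cN(\omega)$ be the space of vectors in $E^s(\omega)^\perp$ that are invisible along $\omega$.

\begin{proposition}\label{prop:N}
The following assertions hold.
\begin{enumerate}[leftmargin=2em]
\item[\rm(1)] Almost surely $B_1(\omega)^*\cN(\sigma\omega)=\cN(\omega)$. In particular $\dim\cN$ is almost surely constant.
\item[\rm(2)] Almost surely, for every $\eps>0$ there is $C$ such that, for all $\varphi_0\in\cN(\omega)$, the vectors $\varphi_j=(B_j^*)^{-1}\varphi_0$ satisfy $|\varphi_j|\le Ce^{\eps j}|\varphi_k|$ for $0\le k\le j$.
\item[\rm(3)] There are $n,N$ such that $\mathbf E\log\max\{e^{-n},\|M_{n,N}|_{\cN^\perp}\|\}<0$.
\end{enumerate}
\end{proposition}

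\begin{proof}
(1) By definition, the injective map $B_1(\omega)^*$ sends $\cN(\sigma\omega)$ into $\cN(\omega)$. The two dimensions have the same expectation, so they agree almost surely.

(2) Since $(\varphi_j,v)=(\varphi_0,B_j^{-1}\pi(\sigma^j\omega)v)$, the norm $\beta_j$ of $(B_j^*)^{-1}$ on $(E^s)^\perp$ grows subexponentially. As $|\log\beta_j|\le Cj$, we can choose $m$ with $\mathbf E\log\beta_m<\eps m/2$. Submultiplicativity, averaged over the $m$ possible offsets, gives
\[
\log\frac{|\varphi_j|}{|\varphi_k|}\le\frac1m\sum_{i=k}^{j-1}\log\beta_m(\sigma^i\omega)+Cm .
\]
Birkhoff's theorem now gives the claim. (If $E^u=\{0\}$, there is nothing to prove.)

(3) The ranges $R_m(\omega)$ of $A_{m,m}(\sigma^{-m}\omega)$ increase with $m$, and $E^s$ has finite codimension. Hence $\cN^\perp=E^s+R_m$ for all large $m$. By (1), $B_m$ maps $\cN(\omega)^\perp$ into $\cN(\sigma^m\omega)^\perp$. Given $\eps>0$, we can thus choose $m$ and $K$ such that the following holds with probability at least $1-\eps$: for every unit $v\in\cN(\omega)^\perp$ there is $\xi$ with $|\xi|\le K$ and $B_mv+A_{m,m}\xi\in E^s(\sigma^m\omega)$.

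Extend $\xi$ by zero. For large $n$ and all $N\ge m$, we get $|B_nv+A_{n,N}\xi|\le e^{-\lambda_0n}$ with probability at least $1-2\eps$. Choose $N\ge K^2e^{2\lambda_0n}$. By minimality, $\|M_{n,N}|_{\cN^\perp}\|\le\sqrt2\,e^{-\lambda_0n}$ on this event. Elsewhere $\|M_{n,N}\|\le e^{Cn}$, with $C$ independent of $\eps$. Taking $\eps$ small, and then $n$ large, proves (3).
\end{proof}

\subsubsection{From invisible vectors to hidden vectors}
This is the main step of the proof.

\begin{proposition}\label{prop:hidden}
Suppose that $\ell$ contains $N$ modes for every $N$, and that $\dim\cN>0$ for some ergodic $\mu$. Then some trajectory has a nonzero hidden vector.
\end{proposition}

\begin{proof}
Fix $n,N$ as in Proposition~\ref{prop:N}(3). In this proof, time is counted in blocks of $n$ steps. Thus $\sigma$ stands for $\sigma^n$, and $x_k,\zeta_k,\Phi_k,M_k,F_k,\cN_k$ refer to the $k$th block. The space $\cN_{k+1}$ is orthogonal to the controls of block $k$. Hence $M_k\cN_k^\perp\subset\cN_{k+1}^\perp$, and each $\varphi_0\in\cN_0$ determines vectors $\varphi_k\in\cN_k$ with $M_k^*\varphi_{k+1}=\varphi_k$.

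Put $q_k=\|M_k|_{\cN_k^\perp}\|$, and choose $\delta_1>0$ with $\mathbf E\log(q_0+\delta_1)<0$. By Birkhoff's theorem there are $\lambda>0$ and a $\sigma$-invariant set of positive probability on which
\begin{equation}\label{eq:birk}
\lim_k\frac1k\sum_{i<k}\log(q_i+\delta_1)<-\lambda .
\end{equation}
We replace $\mathbf P$ by its conditioning on this set. Up to null sets, an invariant set is measurable with respect to the arbitrarily remote past. So each $\zeta_k$ still has law $\ell^{\otimes n}$ and is independent of the past.

We shall use the two-constants theorem in the following form. There are absolute constants $C$ and $p_0\in(0,1)$ such that, if a holomorphic function on the unit disc is bounded by $1$, and by $\eps$ on a subset of $[-\frac13,\frac13]$ of measure at least $\frac13$, then it is bounded by $C\eps^{p_0}$ for $|s|\le\frac23$. Put $\varkappa=p_0\lambda/4$.

\medskip\noindent\textbf{Step 1 (The stable manifold).}
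Fix a typical $\omega$, and let $\Pi_k$ be the orthogonal projection onto $\cN_k$. Let $X_\varkappa$ be the space of complex sequences with $\sup_{k\ge0}e^{\varkappa k}|w_k|<\infty$. Given $y$ in the complexification of $\cN_0^\perp$ and $g\in X_{2\varkappa}$, we solve
\[
w_{k+1}=M_kw_k+g_k,\qquad(1-\Pi_0)w_0=y,
\]
as follows. First define $\Pi_kw_k$ by
\[
(\varphi_k,w_k)=-\sum_{j\ge k}(\varphi_{j+1},g_j),\qquad\varphi_0\in\cN_0 .
\]
Proposition~\ref{prop:N}(2), with $\eps=\varkappa/2$, gives $|\Pi_kw_k|\le Ce^{-3\varkappa k/2}\|g\|$. Then solve forward for $(1-\Pi_k)w_k$. By \eqref{eq:birk},
\[
\|M_{j-1}\cdots M_k|_{\cN_k^\perp}\|\le Ce^{\varkappa j/2}e^{-\lambda(j-k)},\qquad0\le k\le j .
\]
Since $\lambda>2\varkappa$, we obtain a bounded linear map $(y,g)\mapsto w\in X_\varkappa$.

The map $w\mapsto(F_k(w_k)-M_kw_k)_k$ is holomorphic near $0$ from $X_\varkappa$ to $X_{2\varkappa}$, and vanishes to second order. For small $y$, the contraction principle therefore gives an orbit $\tilde w(y)\in X_\varkappa$ of the maps $F_k$, holomorphic in $y$, with $(1-\Pi_0)\tilde w_0=y$ and $\Pi_0\tilde w_0=O(|y|^2)$. Each coordinate of each Picard iterate is weakly sequentially continuous, and the iterates converge uniformly. Hence
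\[
h_\omega(w)=w-\tilde w_0\big((1-\Pi_0)w\big)
\]
is bounded, holomorphic and weakly sequentially continuous on a small ball. It takes values in the complexification of $\cN_0$, and $Dh_\omega(0)=\Pi_0$.

\medskip\noindent\textbf{Step 2 (Perturbed trajectories are typical).}
Fix $m\ge1$ and a control $\xi$ that involves finitely many modes in the blocks $-m,\dots,-1$. For small $s\in\C$, let $x_0+w_0(s)$ be the state reached from $x_{-m}$ when $s\iota\xi$ is added to the noise. Put $w_{k+1}(s)=F_k(w_k(s))$. We shall prove that
\begin{equation}\label{eq:claim}
h_\omega(w_0(s))\equiv0\qquad\text{almost surely.}
\end{equation}

Choose $\delta>0$ and $C_0\ge2$ such that $F_k$ is holomorphic for $|w|<2\delta$, with $|F_k(w)|\le C_0|w|$. We also require that, for real $|w|\le\delta$, the derivative $DF_k(w)$ be within $\delta_1$ of the value of $M_{n,N}$ at $(x_k+w,\zeta_k+\iota\Phi_kw)$. Define
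\[
\nu(s)=\min\{k\ge0:|w_k(s)|>\delta e^{-\varkappa k}\},\qquad\tau(r)=\min_{|s|\le r}\nu(s),
\]
with the value $\infty$ allowed. Then $\tau(r)$ increases to $\infty$ as $r\downarrow0$.

For real $s$, let $\omega^s$ be the path obtained from $\omega$ by adding $s\iota\xi$ to the noise in the blocks $-m,\dots,-1$, and $\iota\Phi_kw_k(s)$ in the blocks $0\le k<\nu(s)$. Its state at time $k\le\nu(s)$ is $x_k+w_k(s)$. Both $w_k(s)$ and the event $\{k<\nu(s)\}$ depend only on the blocks before $k$. Apply Lemma~\ref{lem:TV} conditionally on the past, one block at a time. It shows that the total variation distance between the law of $\omega^s$ and $\mathbf P$ is at most
\begin{equation}\label{eq:TVpath}
C|s|+C\sum_{k\ge0}\min\{C_0^k|s|,\ e^{-\varkappa k}\},
\end{equation}
which tends to $0$ with $s$.

Let $\Omega_K$ be the set of trajectories along which Proposition~\ref{prop:N}(1) holds at all times and $\prod_{i<k}(q_i+\delta_1)\le Ke^{-\lambda k}$ for all $k\ge0$. Then $\mathbf P(\Omega_K)\to1$ as $K\to\infty$. Suppose that $\omega^s\in\Omega_K$. The derivative $\partial_sw_k(s)$ is produced by controls acting on the linearization along $\omega^s$. It is therefore orthogonal to $\cN(\sigma^k\omega^s)$. By the choice of $\delta$,
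\begin{equation}\label{eq:tangent}
|\partial_sw_k(s)|\le CKe^{-\lambda k}\qquad\text{for }k\le\nu(s).
\end{equation}

\medskip\noindent\textbf{Step 3 (Improvement from one scale to the next).}
Call $r=2^{-j}$ \emph{good} if $\omega^s\in\Omega_K$ for at least half of the $s\in[-r/4,r/4]$. Let $r$ be good and small, and suppose that $k=\tau(r)$ is finite. On $|s|\le r$, the function $w_k$ is holomorphic and bounded by $C_0\delta$. So $r|\partial_sw_k|\le C$ on $|s|\le3r/4$. We combine this with \eqref{eq:tangent} through the two-constants theorem, and integrate from $s=0$. This gives
\[
|w_k(s)|\le C_Ke^{-4\varkappa k}\qquad\text{for }|s|\le r/2 .
\]
Put $c=\varkappa/(\varkappa+\log C_0)$. For $k\le i\le(1+c)k$ and $|s|\le r/2$, it follows that
\[
|w_i(s)|\le C_0^{i-k}C_Ke^{-4\varkappa k}\le\delta e^{-\varkappa i},
\]
provided that $k$ is large. Hence $\tau(r/2)\ge(1+c)\tau(r)$ for every small good $r$.

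Given $\eps>0$, choose $K$ with $\mathbf P(\Omega_K)>1-\eps$. By \eqref{eq:TVpath}, Fubini's theorem and Markov's inequality, each small scale is good with probability at least $1-4\eps$. By Markov's inequality and Fatou's lemma, with probability at least $1-8\eps$ there are infinitely many $j$ such that at least half of the first $j$ scales are good. Along these $j$, the number $\tau(2^{-j})$ grows exponentially. Since $\eps$ is arbitrary,
\begin{equation}\label{eq:tau}
\limsup_{r\to0}\frac{\tau(r)}{\log(1/r)}=\infty\qquad\text{almost surely.}
\end{equation}

\medskip\noindent\textbf{Step 4 (Conclusion).}
Suppose that $h_\omega(w_0(s))=s^j\varphi_0+O(s^{j+1})$, where $j\ge1$ and $\varphi_0\in\cN_0$. Let $\tilde w_k(s)=\tilde w_k((1-\Pi_0)w_0(s))$. Both $w_k(s)$ and $\tilde w_k(s)$ are orbits of the maps $F_k$, so
\[
w_k(s)-\tilde w_k(s)=s^jM_{k-1}\cdots M_0\varphi_0+O(s^{j+1}).
\]
Pair this with $\varphi_k$, and apply Cauchy's estimate on $|s|\le r$. For small $r$ and $k<\tau(r)$ we obtain
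\[
|\varphi_0|^2\le C|\varphi_k|\,r^{-j}e^{-\varkappa k}\le Cr^{-j}e^{-\varkappa k/2}.
\]
By \eqref{eq:tau}, $\varphi_0=0$. Induction on $j$ proves \eqref{eq:claim}.

Almost surely, \eqref{eq:claim} holds for all $m$, all rational $\xi$ and all shifts of $\omega$. Fix such an $\omega$ and a nonzero $\varphi_0\in\cN_0$, and put $h(x)=(\varphi_m,h_{\sigma^m\omega}(x-x_m))$. As a function of the control in the blocks $-m,\dots,m-1$, the value of $h$ at the final state is holomorphic on a ball. It vanishes on a dense set of lines through the origin, hence identically. Also $Dh(x_m)=(\varphi_m,\cdot)$. Since $m$ is arbitrary, $\varphi_0$ is hidden.
\end{proof}

\subsubsection{End of the proof}

\begin{lemma}\label{lem:uniform}
If $\cN=\{0\}$ for every ergodic invariant measure on $\cY$, then \eqref{eq:mean} holds for some $n,N$.
\end{lemma}

\begin{proof}
The function $Q_n=\inf_NQ_{n,N}$ is upper semicontinuous. The penalty vanishes as $N\to\infty$, so $Q_n\le\max\{e^{-n},\|B_n+A_{n,N}\Psi\|\}$ for every $N$ and every bounded linear map $\Psi\colon\cX\to\R^{nN}$. Concatenating feedbacks shows that $Q_{n+m}\le(Q_m\circ\sigma^n)Q_n$. For an invariant measure $\mu$, put
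\[
\Lambda(\mu)=\lim_m\frac1m\int\E_x\log Q_m\,\mu(dx)=\inf_m\frac1m\int\E_x\log Q_m\,\mu(dx).
\]
By Proposition~\ref{prop:N}(3), $\Lambda(\mu)<0$ if $\mu$ is ergodic. By the ergodic decomposition, this holds for every invariant $\mu$ on $\cY$.

Suppose that for each $n$ there is $y_n\in\cY$ with $\E_{y_n}\log Q_n\ge0$. Any limit point $\mu$ of $n^{-1}\sum_{k<n}P_k(y_n,\cdot)$ is invariant. For fixed $m$,
\[
\log Q_n\le\frac1m\sum_{k<n}\log Q_m\circ\sigma^k+Cm .
\]
Upper semicontinuity then gives $\Lambda(\mu)\ge0$, a contradiction. So there is $n$ with $\E_x\log Q_n<0$ for all $x\in\cY$. The continuous functions $x\mapsto\E_x\log Q_{n,N}$ decrease to this limit, and \eqref{eq:mean} follows by compactness.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
Suppose that the statement fails for every $N$, and let $\ell_N$ be a counterexample. Along a subsequence, $\ell_N$ converges weakly to a law $\ell$ on $\cE$.

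Under {\bf(C)}, fix $N'$. In the decomposition of $\ell_N$ with $N'$ modes, the amplitudes and the remainders $\zeta'$ are uniformly bounded, because $\cE$ is bounded. Passing to the limit, we see that $\ell$ contains $N'$ modes with amplitudes at least $c_i$. By Proposition~\ref{prop:hidden}, $\cN=\{0\}$ for every ergodic invariant measure associated with $\ell$. Under {\bf(C$'$)} this is immediate.

In both cases Lemma~\ref{lem:uniform} gives \eqref{eq:mean} for $\ell$ and some pair $(n,N_0)$. Since $Q_{n,N_0}$ is continuous on $\cY\times\cE^n$, the same inequality holds for $\ell_N$ when $N$ is large in the subsequence. This contradicts Proposition~\ref{prop:coupling}.
\end{proof}

\section{Estimates for the damped wave equation}\label{sec:waves}

\subsection{The linear problem}
Let $I=(t_-,t_+)$ be a bounded interval, and $D_I=I\times D$. Put $\|r\|_*=\sup_{t\in\overline I}\|r[t]\|_{\cH}$. For a complex potential $V\in L^\infty(I;L^3)$, let $r=\cK F$ solve
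\[
(\Box_a+V)r=F,\qquad r[t_-]=0.
\]
The embedding $H^1\subset L^6$ and Gronwall's inequality give $\|\cK F\|_*\le C\|F\|_{L^2(D_I)}$. If $F\in H^1(I;L^2)$ vanishes near $t_-$, we also have
\begin{equation}\label{eq:quasistatic}
\|\cK F\|_*\le C\|\partial_tF\|_{L^2(I;H^{-1})}.
\end{equation}
Indeed, let $Z=(-\Delta)^{-1}F$. The pair $(r-Z,\partial_tr)$ solves the first-order form of the equation with source $(-\partial_tZ,-VZ)\in L^2(I;\cH)$. The constants depend only on $D$, $a$, $I$ and the norm of $V$.

\subsection{The nonlinear problem}
The equation $\Box_au+u^3=f$ is globally well posed in $\cH$. Let $U(t)$ be the group associated with $\Box_av=0$. We use the following results, which are Lemma 3.1, Propositions 3.3 and 3.4, Theorem 4.1(1) and Corollary 4.2 of \cite{LWXZZ}. Assertion (1) goes back to \cite{Zuazua}; see also \cite{JL}.

\begin{proposition}\label{prop:known}
Assume {\bf(S1)}, and let $B_0>0$.
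\begin{enumerate}[leftmargin=2em]
\item[\rm(1)] The norm $\|U(t)\|_{\mathcal L(\cH)}$ decays exponentially. If $f=0$, then $u[t]\to0$ in $\cH$, uniformly for bounded data.
\item[\rm(2)] There are a bounded set $\mathscr B\subset\cH^{4/7}$ and $C,\kappa>0$ such that, if $\|f\|_{L^\infty(\R^+;H^{4/7})}\le B_0$, then $\dist_{\cH}(u[t],\mathscr B)\le C(1+E(u[0]))e^{-\kappa t}$.
\item[\rm(3)] For such $f$, and for $u[0]$ in a bounded subset of $\cH^{4/7}$, the path $u[t]$ is continuous in $\cH^{4/7}$ and bounded there, uniformly in $t\ge0$.
\end{enumerate}
\end{proposition}

Fix $T>0$. Put $\cX=\cH$, $\cZ=L^2((0,T)\times D)$, $S(u^0,f)=u[T]$ and
\[
\cE=\{f\in\cZ:\|f\|_{L^\infty(0,T;H^{4/7})}\le B_0\}.
\]
This set is bounded, closed and convex, hence weakly compact. Let $\cY$ be the closure in $\cH$ of $\bigcup_{n\ge0}S_n(\mathscr B;\cE^n)$.

\begin{lemma}\label{lem:R}
Hypotheses {\bf(AC)} and {\bf(R)} hold, with $\mathcal V=C(1+E)$ and $U=U(T)$.
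\end{lemma}

\begin{proof}
The set $\cY$ is invariant and bounded in $\cH^{4/7}$, hence compact in $\cH$. So {\bf(AC)} follows from Proposition~\ref{prop:known}.

If the data of a solution $u$ are perturbed, the difference $w$ satisfies
\[
(\Box_a+3u^2)w=F-3uw^2-w^3 .
\]
The right-hand side is a continuous polynomial in $w$ from $H^1$ to $L^2$. The contraction principle gives the holomorphic extensions and the bounds on derivatives, uniformly on bounded sets. A sequence bounded for $\|\cdot\|_*$ is relatively compact in $C([0,T];L^q)$ for $q<6$, so its cubes pass to weak limits. By uniqueness, $S$ and its extensions are weakly sequentially continuous.

The solutions with data in $\cY\times\cE$ are bounded in $C([0,T];\cH^{4/7})$. Hence $u[T]\in\cH$ and $u\in C([0,T];H^1)$ depend continuously on these data, and so do the linearized operators. The operator $D_xS$ is invertible, because the linearized equation can be solved backward. Finally, $u$ is bounded, since $H^{11/7}\subset L^\infty$. So Duhamel's formula and the compact embedding $H^1\subset L^2$ show that $D_xS-U(T)$ is compact.
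\end{proof}

\section{Nonlinear controllability from an arbitrary open set}\label{sec:control}

In this section functions are complex-valued unless stated otherwise. Hypothesis {\bf(S1)} is not used; the real coefficient $a$ need only be smooth.

\subsection{Results and outline of proof}
Let $u\in C(\overline I;H^1)\cap C^1(\overline I;L^2)$. For small $z=(F,p)$ in $\mathcal W=L^2(D_I)\times L^\infty(D_I)$, let $w$ solve
\begin{equation}\label{eq:control}
\Box_aw+(u+w)^3-u^3+3p(u+w)=F,\qquad w[t_-]=0 .
\end{equation}
We call $F$ a \emph{source} and $p$ a \emph{potential}. Potentials are auxiliary controls. Let $h$ be a bounded, holomorphic, weakly sequentially continuous function on a complex ball about $0$ in $\cH$, with $h(0)=0$. Put
\[
\fh(z)=h(w[t_+]).
\]

\begin{theorem}\label{thm:control}
Let $G$ be separating. There are open sets $O_i\subset D$, whose union has full measure, and numbers $T_i\ge0$, depending only on $D,a,G$, with the following property. If $\fh(F,0)=0$ for all small $F\in L^2(I)\otimes\spn G$, then
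\[
D\fh(0)(F,0)=0\quad\text{for every }F\in L^2(D_I)\text{ supported in }(t_-+T_i,t_+-T_i)\times O_i .
\]
\end{theorem}

Fix a small open ball $\mathbb B\subset\mathcal W$ centred at $0$, on which $\fh$ is holomorphic, and on which $w$ and the first two derivatives of $h$ at $w[t_+]$ are bounded. By Zorn's lemma there is a maximal complex subspace $\cG\subset\mathcal W$ that contains $(L^2(I)\otimes\spn G)\times\{0\}$ and satisfies $\fh=0$ on $\cG\cap\mathbb B$. We call a source $F$ \emph{admissible} if $(F,0)\in\cG$, and a potential $p$ \emph{admissible} if $(0,p)\in\cG$.

An open set $O\subset D$ is \emph{accessible} if there is $T_O\ge0$, independent of $I,u,h,\cG$, such that every source supported in $(t_-+T_O,t_+-T_O)\times O$ is admissible. By the Lindel\"of property, it suffices to show that almost every point of $D$ lies in an accessible set. Section~\ref{sec:rules} gives rules for producing admissible controls. Section~\ref{sec:first} finds one accessible set, and Section~\ref{sec:spread} passes from it to the whole domain.

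\subsection{Producing admissible controls}\label{sec:rules}
For $z=(F,p)\in\mathbb B$, put $\hat u=u+w$ and $V=3\hat u^2+3p$. Let $\cK$ be the corresponding operator of Section~\ref{sec:waves}. There is $\varphi\in L^2(D_I)$, bounded uniformly in $z$, such that
\[
Dh(w[t_+])\big((\cK F')[t_+]\big)=\int_{D_I}\varphi F'\qquad\text{for all }F'\in L^2(D_I).
\]
For directions $z_i=(F_i,q_i)$, put $r_i=\cK(F_i-3q_i\hat u)$. Differentiating \eqref{eq:control} gives
\begin{align}
D\fh(z)z_1&=\int_{D_I}\varphi\,(F_1-3q_1\hat u),\label{eq:D1}\\
D^2\fh(z)(z_1,z_2)&=-\int_{D_I}\varphi\,(6\hat ur_1r_2+3q_1r_2+3q_2r_1)+D^2h(w[t_+])\big(r_1[t_+],r_2[t_+]\big).\label{eq:D2}
\end{align}
Below, $\Sigma$ is a compact metric space with a finite measure $d\gamma$. Families indexed by $\gamma\in\Sigma$ depend continuously on $\gamma$.

\begin{lemma}\label{lem:extend}
Let $y\in\mathcal W$. Let each $\Lambda_k(z)$ have the form $D\fh(z)y_k$ or $\int_\Sigma D^2\fh(z)(y_k^\gamma,\tilde y_k^\gamma)\,d\gamma$, with directions in $\cG$. Suppose that the $\Lambda_k$ are uniformly bounded on $\mathbb B$ and converge pointwise to $c\,D\fh(z)y$, where $c\neq0$. Then $y\in\cG$. In particular, $\cG$ is weak-$*$ closed.
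\end{lemma}

\begin{proof}
Suppose that, for every $z\in\cG\cap\mathbb B$, the function $s\mapsto\fh(z+sy)$ vanishes at $0$ to order at least $j$. This is true for $j=1$. Differentiating in $z$ along $\cG$, we see that $\Lambda_k(z+sy)$ also vanishes to order at least $j$. By Cauchy's formula and dominated convergence, so does $D\fh(z+sy)y=\partial_s\fh(z+sy)$. Thus $j$ can be replaced by $j+1$. By induction and the identity theorem, $\fh=0$ on $(\cG+\C y)\cap\mathbb B$. Maximality gives $y\in\cG$.

By \eqref{eq:D1}, $D\fh(z)$ is weak-$*$ continuous. So $\cG$ is sequentially weak-$*$ closed, and the Krein--\v Smulian theorem gives the last assertion.
\end{proof}

We need three classes of sequences, indexed by $k$ and depending on $\gamma\in\Sigma$.
\begin{itemize}[leftmargin=2em]
\item Bounded functions $v_k^\gamma$ form a \emph{fast family} if they are uniformly bounded in $L^2(D_I)$, converge weakly to $0$ for each $\gamma$, and $\int_\Sigma|v_k^\gamma|^2d\gamma$ is bounded in $L^\infty(D_I)$.
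\item An \emph{admissible wave} is a fast family of smooth functions, vanishing on $\partial D$ and near $t_\pm$, such that $\Box_av_k^\gamma=F_k^\gamma+R_k^\gamma$. Here $F_k^\gamma$ is an admissible source, and $R_k^\gamma$ is uniformly bounded in $L^2(D_I)$ and converges weakly to $0$ for each $\gamma$.
\item A sequence $r_k^\gamma$ is \emph{negligible} if, for each $\eps>0$, it is the sum of two sequences as follows. The first is uniformly bounded for $\|\cdot\|_*$, and its state at time $t$ converges weakly to $0$ in $\cH$ for all $t$ and $\gamma$. The second satisfies $\limsup_k\int_\Sigma\|\cdot\|_*^2\,d\gamma\le\eps$.
\end{itemize}

\begin{lemma}\label{lem:negl}
Fix $z\in\mathbb B$. Let $r,\tilde r$ be negligible, and let $v$ be a fast family.
\begin{enumerate}[leftmargin=2em]
\item[\rm(1)] For $Y\in L^2(D_I)$, the sequence $\cK(Yv)$ is negligible, and $\int_\Sigma\|\cK(Yv)\|_*^2\,d\gamma\le C\|Y\|_{L^2}^2$.
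\item[\rm(2)] $\int_\Sigma\int_{D_I}|\varphi|(1+|\hat u|)\,|r|\,(|\tilde r|+|v|)\,d\gamma\to0$.
\item[\rm(3)] $\int_\Sigma|D^2h(w[t_+])(r[t_+],\tilde r[t_+])|\,d\gamma\to0$.
\end{enumerate}
The integrals in {\rm(2)} and {\rm(3)} are bounded, uniformly in $z$, in terms of $\int_\Sigma(\|r\|_*^2+\|\tilde r\|_*^2)\,d\gamma$ and the bounds on $v$.
\end{lemma}

\begin{proof}
(1) The estimate follows from the pointwise bound on $\int_\Sigma|v|^2d\gamma$. If $Y$ is bounded, then $Yv$ is uniformly bounded and weakly null in $L^2$, so $\cK(Yv)$ is negligible. A general $Y$ is a bounded function plus a function small in $L^2$.

(2) The function $(\int_\Sigma|r|^2d\gamma)^{1/2}$ is bounded in $L^6(D_I)$ and tends to $0$ in $L^2(D_I)$. The corresponding functions for $\tilde r$ and $v$ are bounded in $L^6(D_I)$. So the products converge weakly to $0$ in $L^3(D_I)$, while $|\varphi|(1+|\hat u|)\in L^{3/2}(D_I)$.

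(3) By Cauchy's formula and the weak continuity of $h$, the form $D^2h(w[t_+])$ tends to $0$ on pairs of weakly null sequences. Apply dominated convergence to the bounded parts of $r,\tilde r$, and the Cauchy--Schwarz inequality to the others.
\end{proof}

\begin{lemma}\label{lem:rectify}
Let $v$ be an admissible wave.
\begin{enumerate}[leftmargin=2em]
\item[\rm(1)] If $\tilde v$ is an admissible wave and $\int_\Sigma v_k^\gamma\tilde v_k^\gamma\,d\gamma\to m$ weak-$*$ in $L^\infty$, then $m$ is an admissible potential.
\item[\rm(2)] If $q$ is a fast family of admissible potentials and $\int_\Sigma q_k^\gamma v_k^\gamma\,d\gamma\to m$ weak-$*$ in $L^\infty$, then $m$ is an admissible source.
\end{enumerate}
\end{lemma}

\begin{proof}
The response to the source of $v$ is
\[
\cK F_k^\gamma=v_k^\gamma-\cK(R_k^\gamma+Vv_k^\gamma).
\]
The last term is negligible, and $v_k^\gamma[t_+]=0$. By \eqref{eq:D2} and Lemma~\ref{lem:negl},
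\[
\int_\Sigma D^2\fh(z)\big((F_k^\gamma,0),(\tilde F_k^\gamma,0)\big)\,d\gamma\longrightarrow-6\int_{D_I}\varphi\hat um=2D\fh(z)(0,m).
\]
In case (2), the response $-3\cK(\hat uq_k^\gamma)$ to the potential is negligible. Hence
\[
\int_\Sigma D^2\fh(z)\big((F_k^\gamma,0),(0,q_k^\gamma)\big)\,d\gamma\longrightarrow-3\int_{D_I}\varphi m=-3D\fh(z)(m,0).
\]
Both sequences are uniformly bounded on $\mathbb B$, so Lemma~\ref{lem:extend} applies.
\end{proof}

\subsection{From the profiles to an open set}\label{sec:first}

\begin{proposition}\label{prop:first}
There is a nonempty accessible open set.
\end{proposition}

\begin{proof}
Here $\Sigma$ is a single point. Let $\mathscr S$ be the space of real $g\in C^\infty(\overline D)$ that vanish on $\partial D$ and are such that $\alpha(t)g(x)$ is an admissible source for every $\alpha\in C_c^\infty(I)$. Let $\mathscr M$ be the algebra of real $f\in C^\infty(\overline D)$ such that $\nabla f=0$ on $\partial D$ and $f\mathscr S\subset\mathscr S$. We have $G\subset\mathscr S$.

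Take $g\in\mathscr S$, $f\in\mathscr M$, $\alpha\in C_c^\infty(I)$ and $\tau>\max|\nabla f|$. Put $\psi=\tau t+f(x)$ and $\mathsf d=|\nabla f|^2-\tau^2<0$. Then
\[
\Box_a(e^{ik\psi}A)=e^{ik\psi}\big(k^2\mathsf dA+ik\mathcal TA+\Box_aA\big),\qquad\mathcal T=2\tau\partial_t-2\nabla f\cdot\nabla+a\tau-\Delta f .
\]
Define $A_0=\alpha g/\mathsf d$ and $A_1=-i\mathcal TA_0/\mathsf d$. Both vanish on $\partial D$. The function $v_k=e^{ik\psi}(A_0+A_1/k)$ satisfies
\[
\Box_av_k=k^2e^{ik\psi}\alpha g+e^{ik\psi}\big(i\mathcal TA_1+\Box_aA_0+k^{-1}\Box_aA_1\big).
\]
The first term is admissible, because $e^{ikf}g$ is a uniformly convergent series in the functions $f^ng\in\mathscr S$. The second is bounded and weakly null. So $v_k$ and its conjugate are admissible waves.

By Lemma~\ref{lem:rectify}(1), $\alpha gg'/\mathsf d^2$ is an admissible potential for all $g,g'\in\mathscr S$ and $\alpha\in C_c^\infty(I)$. As $\tau\to\infty$,
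\[
\tau^4\mathsf d^{-2}=1+2\tau^{-2}|\nabla f|^2+O(\tau^{-4}).
\]
Hence $\alpha f_0$ is an admissible potential, both for $f_0=gg'$ and for $f_0=gg'|\nabla f|^2$.

Now let $g''\in\mathscr S$, and let $v_k$ be the wave constructed from $g''$ with $f=0$ and $\tau=1$. Lemma~\ref{lem:rectify}(2), with $q_k=e^{-ikt}\alpha f_0$, shows that $f_0g''\in\mathscr S$. Thus $f_0\in\mathscr M$. By polarization, $\mathscr A(G)\subset\mathscr M$.

Let $O$ be as in Definition~\ref{def:sep}. All functions in $\mathscr A(G)$ vanish at the common zeros of $G$, which include $\partial D$. After shrinking $O$, we may therefore assume that some $g\in G$ has no zero in $O$. By the Stone--Weierstrass theorem, the uniform closure of $\mathscr A(G)$ contains every real function in $C_c(O)$. Since $\cG$ is closed, it contains all sources supported in $I\times O$.
\end{proof}

\subsection{From an open set to the whole domain}\label{sec:spread}

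\begin{proposition}\label{prop:spread}
Let $B(\bar x,R)\subset D$, and suppose that $B(\bar x,R/4)$ meets an accessible set $O$. Then almost every point of $B(\bar x,R/4)$ lies in an accessible set.
\end{proposition}

\begin{proof}
Write $x(s;\gamma)$ for the unit-speed billiard ray with initial point $\gamma=(x,\vartheta)\in D\times\mathbb S^2$. Let $d\gamma$ be the Liouville measure.

\medskip\noindent\textbf{Step 1 (Rays and beams).}
Almost every ray has only transversal reflections and is recurrent; see Appendix~\ref{app}. By Fubini's theorem, for almost every $x_*\in B(\bar x,R/4)$ this holds for almost every direction at $x_*$. Fix such an $x_*$. We can then write $x_*=x_0+s_*\vartheta_0$, where $x_0\in O\cap B(\bar x,R/4)$, $s_*>0$, and the ray issued from $\gamma_0=(x_0,\vartheta_0)$ is transversal and returns to $O$ at some time $L>2s_*$. Note that $x_0+2s_*\vartheta_0\in B(\bar x,3R/4)$.

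Choose a small $\delta\in(0,s_*)$ and a small compact neighbourhood $\Sigma$ of $\gamma_0$ such that the rays $x(s;\gamma)$, for $\gamma\in\Sigma$ and $-\delta\le s\le L+\delta$, satisfy the following.
\begin{itemize}[leftmargin=2em]
\item They have the same finite number of reflections, all transversal.
\item They stay in a compact subset of $O$ when $|s|\le\delta$ or $|s-L|\le\delta$.
\item They are straight, and stay in a compact subset of $D$, when $s\le2s_*+4\delta$.
\end{itemize}
Invariance of the Liouville measure gives, for every $s$ and every Borel set $A\subset D$,
\begin{equation}\label{eq:Liouville}
\big|\{\gamma\in\Sigma:x(s;\gamma)\in A\}\big|\le4\pi|A| .
\end{equation}
Fix $t_*$ at distance more than $T_O+L+s_*+2\delta$ from $t_\pm$, with $t_*\in I$. All the beams below are then supported in the time interval $(t_-+T_O,t_+-T_O)$.

Let $\varpi\in C_c^\infty(-\delta,L+\delta)$ be real and equal to $1$ on $[0,L]$. Let $b_k^\gamma$ be the Gaussian beams of Lemma~\ref{lem:beams}. For $|t_0-(t_*-s_*)|<\delta$, put
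\[
v_k^\gamma(t,x)=\varpi(t-t_0)\,b_k^\gamma(t-t_0,x).
\]
By \eqref{eq:beam2} and \eqref{eq:Liouville}, this is a fast family. The commutator $[\Box_a,\varpi]b_k^\gamma$ is supported at times when the ray lies inside $O$. Its restriction to $O$ is an admissible source, and the rest is $O(1/k)$. So $v_k^\gamma$ is an admissible wave. The same holds for beams along the reversed rays.

Put
\[
e_+(s;\gamma)=\exp\Big(-\int_0^sa(x(s';\gamma))\,ds'\Big),\qquad e_-(s;\gamma)=\exp\Big(-\int_s^La(x(s';\gamma))\,ds'\Big).
\]
Their product $e(\gamma)>0$ does not depend on $s$. Let $\beta\in C(\Sigma)$, and let $\alpha_\pm$ be smooth functions supported within distance less than $\delta$ of $t_*\mp s_*$. Apply Lemma~\ref{lem:rectify}(1) to $\beta v$ and $\bar v$, using \eqref{eq:beam3}, and integrate in $t_0$ against $\alpha_+$. Do the same for the reversed beams. Since $\cG$ is weak-$*$ closed, we obtain the admissible potentials $p_\pm$ defined by
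\begin{equation}\label{eq:ppm}
p_\pm(t,x)\,dx=\iint\beta(\gamma')\,\alpha_\pm(t\mp s)\,\varpi(s)^2\,e_\pm(s;\gamma')\,\delta_{x(s;\gamma')}(dx)\,ds\,d\gamma' .
\end{equation}

\medskip\noindent\textbf{Step 2 (Thin potentials).}
Let $\gamma$ range over a compact subset $\Sigma_0$ of the interior of $\Sigma$. Let $p_\pm^{\gamma,\eps}$ be given by \eqref{eq:ppm}, where $\beta$ is a continuous probability density supported in the $\eps$-ball about $\gamma$, bounded by $C\eps^{-5}$ and depending continuously on $\gamma$. Put $l=\log(1/\eps)$. We omit the indices $\gamma,\eps$.

At time $s$, the rays in this ball lie within $C\eps$ of $x(s;\gamma)$. Their directions lie within $C\eps$ of the finitely many directions taken by the ray $\gamma$. By invariance of the Liouville measure, their positions have density at most $C\eps^{-3}$. Integration in $s$ gives
\begin{equation}\label{eq:tube}
|\partial_t^jp_\pm|\le CW\quad(j=0,1,2),\qquad W=\eps^{-2}\mathbf 1_{\{\dist(x,\Gamma_\gamma)\le C\eps\}},
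\end{equation}
where $\Gamma_\gamma$ is the broken line traced by the ray. The weight $W$ has three properties:
\begin{equation}\label{eq:W}
\int_{\Sigma_0}W\,d\gamma\le C,\qquad\int_DW|y|^2\le Cl\,\|y\|_{H^1}^2,\qquad\Big\|\int\frac{W(x')}{|x-x'|}\,dx'\Big\|_{L^6(D)}\le C .
\end{equation}
The first follows from \eqref{eq:Liouville}, since $W\le C\eps^{-3}\int\mathbf 1_{\{|x-x(s;\gamma)|\le C\eps\}}ds$. For the others, cover the support of $W$ by finitely many cylinders. The second then follows from the planar inequality $\eps^{-2}\int_{|x|<C\eps}|y|^2\le Cl\|y\|_{H^1(\R^2)}^2$. The third holds because the Newtonian potential of a segment has only logarithmic singularities.

By duality, the second property gives $\|Wf\|_{H^{-1}}^2\le Cl\int_DW|f|^2$. Together with \eqref{eq:quasistatic} and the first property, this yields
\begin{equation}\label{eq:response}
\int_{\Sigma_0}\|\cK(Yp_\pm)\|_*^2\,d\gamma\le Cl\,\|Y\|_{H^1(I;L^2)}^2 .
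\end{equation}
Now let $Y\in C^\infty(\overline{D_I})$, and put $Z_\pm=(-\Delta)^{-1}(Yp_\pm)$. The Dirichlet Green function is bounded by $(4\pi|x-x'|)^{-1}$. So \eqref{eq:tube} and \eqref{eq:W} show that $Z_\pm$ and its first two time derivatives are bounded in $L^\infty(I;L^6)$, and that $\|Z_\pm\|_*\le C\sqrt l$. The difference $\cK(Yp_\pm)-Z_\pm$ is the response to the source $-(\partial_t^2+a\partial_t+V)Z_\pm$. Hence
\begin{equation}\label{eq:Z}
\|\cK(Yp_\pm)-Z_\pm\|_*\le C,
\end{equation}
uniformly in $\gamma$ and $\eps$. It follows that $l^{-1/2}\cK(Yp_\pm)$ is negligible along any sequence $\eps\to0$. By \eqref{eq:response} and density, this remains true for every $Y\in H^1(I;L^2)$, and in particular for $Y=\hat u$.

\medskip\noindent\textbf{Step 3 (The collision).}
Let $\beta$ be continuous on $D\times\mathbb S^2$ and supported in $\Sigma_0$. Extend it by zero, and put
\begin{equation}\label{eq:m}
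m(t,x)=\iint\beta(x-s\vartheta,\vartheta)\,\alpha_+(t-s)\,\alpha_-(t+s)\,ds\,d\vartheta .
\end{equation}
We claim that, for $\phi\in L^2(D_I)$ and $Y\in H^1(I;L^2)$,
\begin{equation}\label{eq:collision}
\frac1l\int_{\Sigma_0}\frac{\beta(\gamma)}{e(\gamma)}\int_{D_I}\phi\,p_\pm\,\cK(Yp_\mp)\,dx\,dt\,d\gamma\longrightarrow\frac1{2\pi}\int_{D_I}\phi Ym .
\end{equation}
By \eqref{eq:W},
\[
\int_{D_I}|\phi p_\pm r|\le C\sqrt l\,\|r\|_*\Big(\int_{D_I}W|\phi|^2\Big)^{1/2}.
\]
With \eqref{eq:response}, this bounds the left-hand side of \eqref{eq:collision} by $C\|\phi\|_{L^2}\|Y\|_{H^1(I;L^2)}$, uniformly in $\eps$ and $z$. We may therefore assume that $\phi$ and $Y$ are smooth. By \eqref{eq:Z}, we may then replace $\cK(Yp_\mp)$ by $Z_\mp$, with an error $O(l^{-1/2})$.

We treat the upper sign, the other being symmetric. By \eqref{eq:ppm}, we have to evaluate $Z_-(t,x)$ at points $x=x(s;\gamma')$ with $\alpha_+(t-s)\ne0$. Denote by $(s',\gamma'')$ the integration variables of $p_-$. If $\alpha_-(t+s')\ne0$, then $|s+s'-2s_*|<2\delta$. As $s,s'\ge-\delta$, both are smaller than $2s_*+3\delta$. So only the first straight portion of the rays contributes. There the Green function equals $(4\pi|x-x'|)^{-1}+O(1)$.

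Let $C_1$ be large. By \eqref{eq:tube}, the range $|s-s'|\le C_1\eps$ contributes $O(1)$ to $Z_-(t,x)$. In the remaining range,
\[
|x(s;\gamma')-x(s';\gamma'')|^{-1}=|s-s'|^{-1}+O\big(\eps|s-s'|^{-2}\big).
\]
The other factors of the integrand differ by $O(|s-s'|+\eps)$ from their values at $(s,\gamma)$. Integrating in $s'$, we find
\[
Z_-(t,x(s;\gamma'))=\frac l{2\pi}\,Y(t,x(s;\gamma))\,\alpha_-(t+s)\,\varpi(s)^2\,e_-(s;\gamma)+O(1),
\]
uniformly in all variables. If $\alpha_+(t-s)\alpha_-(t+s)\ne0$, then $|s-s_*|<\delta$, so that $\varpi(s)=1$ and $x(s;(x,\vartheta))=x+s\vartheta$. Inserting the last formula into the integral against $\phi p_+$ proves \eqref{eq:collision}.

We now apply \eqref{eq:D2} with $r_\pm=-3\cK(\hat up_\pm)$. The sequences $l^{-1/2}r_\pm$ are negligible. By Lemma~\ref{lem:negl}, the terms containing $\hat ur_+r_-$ and $D^2h$ do not contribute, and \eqref{eq:collision} gives
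\[
\frac1l\int_{\Sigma_0}\frac\beta e\,D^2\fh(z)\big((0,p_+),(0,p_-)\big)\,d\gamma\longrightarrow\frac9\pi\int_{D_I}\varphi\hat um=-\frac3\pi D\fh(z)(0,m).
\]
The left-hand side is uniformly bounded on $\mathbb B$. By Lemma~\ref{lem:extend}, $m$ is an admissible potential.

\medskip\noindent\textbf{Step 4 (Local controls).}
By uniform approximation, the product $\alpha_+(t-s)\alpha_-(t+s)$ in \eqref{eq:m} can be replaced by any continuous function with compact support in $\{|t-t_*|+|s-s_*|<\delta\}$. Take $\alpha(t)$, supported in $|t-t_*|<\delta/2$, times an approximate identity at $s=s_*$. Take also $\beta(x,\vartheta)=f(x+s_*\vartheta)\beta_1(\vartheta)$. Here $\beta_1$ is a probability density concentrated near $\vartheta_0$, and $f\in C_c(O')$ for a small ball $O'$ centred at $x_*$. In the limit, \eqref{eq:m} becomes $\alpha(t)f(x)$. Since $\cG$ is weak-$*$ closed, every bounded potential $q_0$ supported in $(t_*-\delta/2,t_*+\delta/2)\times O'$ is admissible.

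Finally, let $v_k^\gamma$ be the wave of Step 1 with $t_0=t_*-s_*$. Then $q_0\bar v_k^\gamma$ is a fast family of admissible potentials. By Lemma~\ref{lem:rectify}(2), $q_0m_0$ is an admissible source, where $m_0$ is the weak-$*$ limit of $\int_\Sigma|v_k^\gamma|^2d\gamma$. Near $(t_*,x_*)$,
\[
m_0(t,x)=\int_{\mathbb S^2}\mathbf 1_\Sigma(x-s\vartheta,\vartheta)\,e_+\big(s;(x-s\vartheta,\vartheta)\big)\,d\vartheta,\qquad s=t-t_0,
\]
and this has a positive lower bound. So all sources supported in a small neighbourhood $(t_*-\delta',t_*+\delta')\times O''$ of $(t_*,x_*)$ are admissible. Neither $\delta'$ nor $O''$ depends on $t_*,I,u,h,\cG$. Letting $t_*$ vary, we conclude that $O''$ is accessible, with $T_{O''}=T_O+L+s_*+2\delta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:control}]
Let $D_*$ be the union of the accessible sets. It is nonempty by Proposition~\ref{prop:first}. By Proposition~\ref{prop:spread}, each point of $D\cap\overline{D_*}$ has a neighbourhood in which $D_*$ has full measure. So $D\cap\overline{D_*}$ is open and closed in the connected set $D$, and $D_*$ has full measure in $D$.
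\end{proof}

\section{Exponential mixing for random nonlinear wave equations}\label{sec:end}

We use the spaces $\cX,\cZ,\cE,\cY$ of Section~\ref{sec:waves}. By \eqref{eq:size}, the law $\ell$ of one period of the noise is carried by $\cE$. Hypotheses {\bf(AC)} and {\bf(R)} hold by Lemma~\ref{lem:R}.

\subsection{Irreducibility}
We argue as in \cite{LWXZZ}. Given $\eps>0$, Proposition~\ref{prop:known}(1) provides $m$ such that $S_m(\cY;0)\subset B(0,\eps/2)$. By Lipschitz continuity, $S_m(\cY;\zeta)\subset B(0,\eps)$ when all the $\zeta_k$ are small in $\cZ$. This event has positive probability, by {\bf(S2)} and the uniform convergence of the series \eqref{eq:noise}. So {\bf(I)} holds with $x_*=0$.

\subsection{Nonlinear controllability}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Let $G=\{g_1,\dots,g_J\}$. Let the $\se_i$ enumerate the functions $\alpha_k^T(t)g_j(x)$ with $j\le J$. Then $\mathcal U=L^2(0,T)\otimes\spn G$. A trajectory corresponds to a solution $u$ defined for all times. For $F\in L^2((-T,0)\times D)$, let $r_F$ solve $(\Box_a+3u^2)r_F=F$, with zero data at time $-T$.

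Let $\varphi$ be hidden along this trajectory. For arbitrarily large $n$, Definition~\ref{def:hidden} provides a function $h$. After a translation, it satisfies the hypothesis of Theorem~\ref{thm:control} on $I=(-nT,nT)$. For $F$ as above,
\[
D\fh(0)(F,0)=(\varphi,r_F[0])_{\cH}.
\]
Taking $nT>T+T_i$, we see that this vanishes when $F$ is supported in $(-T,0)\times O_i$. The sets $O_i$ cover $D$ up to a null set, so it vanishes for every $F$.

The states $r_F[0]$ are dense in $\cH$. Indeed, for $w_0,w_1\in C_c^\infty(D)$ one can take for $r_F$ the function $w_0+tw_1$, multiplied by a cut-off in time. Hence $\varphi=0$. This proves {\bf(C)}, and Theorem~\ref{thm:criterion} gives the first assertion. For the second, take $c_k=\min_{j\le J}b_{jk}$.
\end{proof}

\subsection{Separating profiles}

\begin{proof}[Proof of Corollary~\ref{cor:C}]
(1) The functions $f_0=g^2$ and $f_{n+1}=f_0\nabla f_0\cdot\nabla f_n$ belong to $\mathscr A(\{g\})$. Put $\Theta=(f_0,f_1,f_2,f_3)$. Suppose that, at some point $x_0\in D$,
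\begin{equation}\label{eq:star}
D\Theta(x_0)\text{ is injective},\qquad\Theta^{-1}(\Theta(x_0))=\{x_0\}.
\end{equation}
Then $\Theta$ is bi-Lipschitz on a small ball $B$ about $x_0$. For a smaller ball $O$, the sets $\Theta(O)$ and $\Theta(\overline D\setminus B)$ are at positive distance. Both properties persist under $C^1$-small perturbations of $\Theta$. So all profiles near $g$ are separating, and it remains to show that \eqref{eq:star} is a dense condition.

Let $g\ne0$. By Sard's theorem, $f_0$ has a nonempty regular level set $\Xi=\{f_0=c\}$ with $c>0$. This is a compact surface inside $\{g\neq0\}$. For $n\in\{1,2,3\}$, replace $f_0$ by $f_0+(f_0-c)^n\psi$, where $\psi$ is small, smooth and supported near $\Xi$. This comes from a small smooth change of $g$, and leaves $\Xi$ unchanged. On $\Xi$ it does not change the $f_i$ with $i<n$. Its effect on $f_n|_\Xi$ is as follows:
\begin{itemize}[leftmargin=2em]
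\item for $n=1$, the positive function $f_1=c|\nabla f_0|^2$ is multiplied by $(1+\psi)^2$;
\item for $n=2,3$, the term $2\,n!\,c^n|\nabla f_0|^{2n}\psi$ is added to $f_n$.
\end{itemize}
With $n=1$, we arrange that $f_1|_\Xi$ attains its maximum at a single point $x_0$. With $n=2$ and then $n=3$, we arrange that the differentials of $f_2|_\Xi$ and $f_3|_\Xi$ at $x_0$ are independent. Then \eqref{eq:star} holds.

(2) The functions $\chi e_j$ are profiles, since $e_j$ does not vanish on any open set. Choose $\psi\in C_c^\infty(D\cap\{\chi\ne0\})$ with $\psi\ge0$ and $\psi=1$ on a ball $B(x_0,3r)$. The eigenfunction expansion of a function in $C_c^\infty(D)$ converges in $C^1(\overline D)$. Hence $(\psi,(x-x_0)\psi)$ can be approximated in $C^1(\overline D)$ by a map $\Theta$ with components in $\spn\{\chi e_j:j\le J\}$.

Let $x\in B(x_0,r)$ and $y\in\overline D$, and suppose that all products of two of these profiles agree at $x$ and $y$. Then $\Theta(y)=\pm\Theta(x)$. If the approximation is close enough, the first component shows that the sign is $+$ and that $\psi(y)$ is close to $1$. The other components then show that $y\in B(x_0,2r)$. On this ball $\Theta$ is injective, so $y=x$.

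(3) Let the $\se_i$ enumerate all the functions $\alpha_k^T\chi e_j$. We check {\bf(C$'$)}. An invisible vector is represented by a solution $\phi$ of the adjoint equation
\[
(\Box-a\partial_t+3u^2)\phi=0,\qquad\phi[t]\in\cH^{-1},
\]
with $\chi\phi=0$ for $t<0$. By Proposition~\ref{prop:known}(3), $u$ is continuous and bounded with values in $H^{11/7}$. For such $u$ and a $\Gamma$-type $\chi$, \cite[Lemma 5.2(1)]{LWXZZ} states that
\[
\|\phi[0]\|_{\cH^{-1}}^2\le C\int_{-T'}^0\|\chi\phi(t)\|_{L^2}^2\,dt
\]
for large $T'$. Hence $\phi=0$. The last assertion of Theorem~\ref{thm:criterion} completes the proof.
\end{proof}

\appendix

\section{Billiards and Gaussian beams}\label{app}

For almost every $\gamma\in D\times\mathbb S^2$, the billiard ray $x(s;\gamma)$ is defined for all $s\in\R$, and has finitely many reflections in each bounded time interval, all of them transversal. The billiard flow preserves the Liouville measure; see \cite[Chapter 6]{CFS}. By Poincar\'e's theorem, almost every ray is recurrent. Near a transversal ray, and on bounded time intervals, the reflection times and the straight pieces depend smoothly on $\gamma$.

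The next lemma is the classical construction of reflected Gaussian beams \cite{Ralston}; see also \cite{MZ}.

\begin{lemma}\label{lem:beams}
Let $x(t;\gamma)$, $\gamma\in\Sigma$, be a compact family of billiard rays on a compact time interval containing $0$. Suppose that they have the same number of reflections, all transversal and none at the endpoints. Then there are smooth functions $b_k^\gamma(t,x)$, vanishing on $\partial D$ and continuous in $\gamma$ with values in $C^2$, such that, uniformly in $\gamma$, $\|\Box_ab_k^\gamma\|_{L^2}\le C/k$ and
\begin{equation}\label{eq:beam2}
|b_k^\gamma|+k^{-1}|\partial_tb_k^\gamma|\le Ck^{3/4}e^{-ck|x-x(t;\gamma)|^2}+Ck^{-2}.
\end{equation}
Moreover, if $t$ is not a reflection time, then, weakly as measures,
\begin{equation}\label{eq:beam3}
|b_k^\gamma(t,x)|^2\,dx\longrightarrow\exp\Big(-\int_0^ta(x(s;\gamma))\,ds\Big)\,\delta_{x(t;\gamma)} .
\end{equation}
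\end{lemma}

We recall the construction in order to point out why it has this form. Each straight piece of the ray is slightly extended beyond its ends. Along it one takes a cut-off of $k^{3/4}e^{ik\psi}\sum_jk^{-j}A_j$, a finite sum in which $\psi$ and the $A_j$ are polynomials in $x-x(t)$. The phase is real on the ray, and $\operatorname{Im}\nabla_x^2\psi$ is positive definite. The eikonal and transport equations are solved to a high fixed order on the ray. The damping enters only the transport equations, the first of which gives
\[
|A_0|^2\big(\det\operatorname{Im}\nabla_x^2\psi\big)^{-1/2}=C\exp\Big(-\int_0^ta(x(s))\,ds\Big).
\]
After normalization, this is \eqref{eq:beam3}.

At a reflection, the phases are matched and the amplitudes are made opposite on $\R\times\partial D$, to high order. The remaining boundary trace is smaller than any prescribed power of $k^{-1}$, and is removed by subtracting an extension. By transversality, the distance from a point of $\overline D$ to an extended piece at time $t$ controls its distance to the reflected ray at that time. This gives \eqref{eq:beam2}. All coefficients solve ordinary differential equations whose data depend smoothly on $\gamma$, so the estimates are uniform on $\Sigma$.

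\end{document}
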